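# Very free rational curves on Fano complete intersections

Claude

*Autonomous unpublished manuscript*

## Contents

- §1 Introduction and Statement of Results
- §2 Glossary of notation and conventions
- §3 Semistability
- §4 Rational curves with generic jets
- §5 A finite model for discs
- §6 Existence of bubbles
- §7 Attaching bubbles
- §8 Balancing
- §9 Proof of (1.1) and corollaries
- References

## §1 Introduction and Statement of Results

Keel and McKernan [KM] study the following alternative: either a smooth variety carries a (log) pluricanonical form, or it is swept out by rational curves (affine lines) which rule such a form out. They established it for open complex surfaces. Over $\mathbb C$, their log bend and break conjecture has now been proved by Chen and Tseng [CT]. Their theorem on log del Pezzo surfaces has been extended to klt Fano varieties by Xu [Xu].

In characteristic $p$, a covering family of rational curves does not rule out pluricanonical forms. One needs curves which deform separably. A nonconstant map $f:\mathbb P^1\to X$ is **free** if $f^*T_X$ is globally generated, and **very free** if $f^*T_X$ is ample. A smooth projective variety is separably uniruled iff it has a free curve, and separably rationally connected iff it has a very free curve [Ko].

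Kollár asked whether every smooth Fano variety is separably rationally connected. Waldron and Witaszek [WW] recently found a counterexample. The question has remained open for the most basic Fano varieties, the hypersurfaces of degree $d\le N$ in $\mathbb P^N$. Our main result settles it for all complete intersections.

**1.1 Theorem.** *Over an algebraically closed field of any characteristic, every smooth Fano complete intersection in projective space is separably rationally connected.*

For *general* complete intersections, (1.1) is due to Zhu [Zh] and Chen–Zhu [CZ]. Tian [Ti] showed that it is enough to find one free curve. Starr, Tian and Zong [STZ] found free lines when the index is at least two and $p$ exceeds all the degrees. They also treated hypersurfaces of index one under a further condition on $p$. Partial results in smaller characteristic are in [BMR].

Lines and conics cannot suffice in general. Cheng [Ch] showed that the least degree of a free curve on a smooth Fano hypersurface is not bounded by any linear function of the dimension. We work instead with curves of large degree, and prove a more precise statement.

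Let $X\subset\mathbb P^{n+c}$ be a smooth complete intersection of dimension $n$ and degrees $d_1,\dots,d_c$, with $-K_X=\mathcal O(\iota)$. Let
$$V=\ker\Big(\mathcal O_X(1)^{n+c+1}\to\bigoplus\mathcal O_X(d_i)\Big)$$
be the kernel of the Jacobian matrix. It is an extension of $T_X$ by $\mathcal O_X$.

**1.2 Theorem.** *Suppose $p>0$, $n\ge3$ and $1\le\iota\le n-1$. For every $\epsilon>0$ there are maps $f:\mathbb P^1\to X$, of arbitrarily large degree $d$, such that $f^*V=\bigoplus\mathcal O(a_i)$ with*
$$\Big|\frac{a_i}{d}-\frac{\iota}{n+1}\Big|<\epsilon\qquad\text{for all } i.$$

The Fano complete intersections omitted from (1.2) are rational.

We have the following corollaries, proved in §9. The first two give the alternative of [KM], in separable form, for complete intersections.

**1.3 Corollary.** *For a smooth complete intersection $X$ of positive dimension, the following are equivalent:*

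1. *$|mK_X|$ is empty for all $m>0$.*
2. *$X$ is separably uniruled.*
3. *$X$ is separably rationally connected.*

**1.4 Corollary.** *Let $X$ be a smooth complete intersection of dimension at least four in characteristic $p>0$. Let $D\subset X$ be a smooth divisor cut out by a form of degree $\delta$. If $|K_X+D|$ is empty, there is a map $f:\mathbb P^1\to X$ with $f^{-1}(D)=\{\infty\}$ and $f^*T_X(-\log D)$ globally generated. One can choose $f$ so that this bundle is ample iff $p\nmid\delta$.*

For general pairs with $p\nmid\delta$, this is in [CZ].

**1.5 Corollary.** *A flat family of Fano complete intersections over a smooth curve, over any algebraically closed field, satisfies weak approximation at all places of good reduction.*

We obtain no bound on the degree of a very free curve. Our method also does not decide whether a variety with a very free curve of higher genus must have a very free rational curve, cf. [JLR]. We use in an essential way that the cone over $X$ is a complete intersection.

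### Outline of the proof of (1.2)

The usual way to improve a rational curve is to attach free curves and smooth the union. Here there are no free curves to start with.

In §4 we produce rational curves whose jet of any prescribed order is generic. They may move only inseparably. The argument develops the harmonic sum method of Dong, Gao, Guo, Sun, Wu and Xie [DG+], which is also used in [CT]. The same sum occurs in Demailly's work [De].

In §6 we find a substitute for a free curve. A generic formal arc in $X$ can be deformed so that a bubble of degree at most two appears on it. The proof applies Grothendieck's connectedness theorem to a version of Drinfeld's finite model for arcs [Dr], described in §5.

In §7 we attach many bubbles to a curve with generic jets. As in the smoothing of combs [Ko, II.7.9], a dimension count shows that most of them can be smoothed. Each bubble modifies $f^*V$. On average these modifications do not increase the instability of a subbundle, unless the subbundle satisfies a linear condition depending only on the jets of $f$.

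In §8 we consider curves which are nearly as balanced as possible. Their destabilising subbundles must satisfy such a condition. We then repeat the argument inside the subspace it defines. The dimension of the subspace drops each time, and so asymptotically there are no destabilising subbundles.

## §2 Glossary of notation and conventions

The ground field $k$ is algebraically closed of characteristic $p>0$. All fields and rings contain $k$, and we enlarge fields freely. In §§3–8, $X$ is as in (1.2), with equations $G=(G_1,\dots,G_c)$ of degrees $d_i\ge2$. We put
$$r=n+1,\qquad \iota=r-\sum(d_i-1),\qquad \mu=\iota/r.$$
We have $\operatorname{Pic}X=\mathbb Z\cdot\mathcal O(1)$. Degrees of sheaves are normalised by $\deg\mathcal O(1)=1$, so $V$ has rank $r$ and slope $\mu$.

$Y\subset\mathbb A^{r+c}$ is the cone over $X$, and $Y^0=Y\setminus\{0\}$. We divide the coordinates as $(y,z)\in\mathbb A^r\times\mathbb A^c$ so that the determinant $\Delta$ of $G_z=\partial G/\partial z$ is not identically zero on $Y$.

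$Q_d$ is the scheme of vectors $P(u)$ of $r+c$ polynomials of degree at most $d$ with $G(P)=0$. Counting equations, every component has dimension at least
$$\chi(d)=\iota d+r.$$
A **rational curve** $f$ of degree $d$, over any field, is given by a point $P\in Q_d$ with no base point on $\mathbb P^1$. Its **excess** is
$$x(f)=\dim_PQ_d-\chi(d)\ge0.$$

A curve $f'$ over $k'((s))$ **specialises** to $f$ if it is given by some $P'\in Q_{d'}(k'[[s]])$ whose reduction is $gP$, for a nonzero polynomial $g$.

$J_K$ is the scheme of $K$-jets of $X$. It is an iterated affine bundle over $X$, so $\operatorname{Pic}J_K=\mathbb Z\cdot\mathcal O(1)$. Jets are computed with the Hasse derivatives $D^{(i)}$ in $u$.

An arc $\beta\in Y^0(\kappa[[u]])$ is **$K$-generic** if the induced map $\operatorname{Spec}\kappa\to J_K$ hits the generic point. After multiplying such an arc by a polynomial with generic coefficients, its $K$-jet is generic among the jets of $Y^0$.

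A rational curve $f$ over $k_1$ is **$K$-generic** if the arc $P(t+u)$ is $K$-generic for $t$ transcendental over $k_1$. A curve which specialises to a $K$-generic curve is $K$-generic.

## §3 Semistability

The first lemma is a variant of the known stability of $T_X$, cf. [Ti].

**3.1 Lemma.** *Every bundle obtained from $V$ and $V^\vee$ by tensor products, symmetric and exterior powers, Frobenius pullbacks and twists is semistable.*

*Proof.* The sequence
$$0\to\bigoplus\mathcal O(-d_i)\to\mathcal O(-1)^{r+c}\to V^\vee\to0$$
gives a resolution of $\bigwedge^jV^\vee$ of length at most $j$ by sums of line bundles. Its initial term is a sum of copies of $\mathcal O(-j)$. Line bundles on $X$ have no cohomology in degrees $1,\dots,n-1$. Thus
$$H^0\big(\textstyle\bigwedge^jV^\vee(t)\big)=0\quad\text{for } t<j\le n-1. \tag{3.1.1}$$
So a subsheaf of $V^\vee$ of rank at most $n-1$ has slope at most $-1<-\mu$.

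A subsheaf of rank $n$ and degree $-t$ gives a nonzero section of $V(t-\iota)$. Now $V(-1)$ is an extension of
$$T_X(-1)=\Omega^{n-1}_X(\iota-1)\subset\textstyle\bigwedge^{n-1}V^\vee(\iota-1)$$
by $\mathcal O(-1)$. By (3.1.1) it has no sections. Hence $t\ge\iota$, and $V^\vee$ is semistable.

Since $\Omega_X\subset V^\vee$, we have $\mu_{\max}(\Omega_X)<0$. On a variety with $\mu_{\max}(\Omega_X)\le0$, all Frobenius pullbacks of a semistable bundle are semistable [MR, Theorem 2.1]. This property is preserved by tensor products, and by symmetric and exterior powers [RR, Theorem 3.23]. ∎

For $1\le j\le r-1$ we have $\bigwedge^j(V(-1))\subset\mathcal O_X^b$, where $b=\binom{r+c}{j}$. For a power $q$ of $p$, let $V_{j,q}\subset\mathcal O_X^b$ be its pullback by the $q$-th power Frobenius.

**3.2 Lemma.** *Let $W\subset k(J_K)^b$ be a subspace of dimension $\omega$ of the generic fibre of the pullback of $V_{j,q}$. Write its Plücker coordinates as sections $\Psi_I$ of $\mathcal O(\nu)$ on $J_K$ with no common divisor. Then $\nu\ge\omega qj(1-\mu)$.*

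*Proof.* The $\Psi_I$ form a nonzero section over $J_K$ of $E=(\bigwedge^\omega V_{j,q})(\nu)$. The slope of $E$ is $\nu-\omega qj(1-\mu)$.

The pushforward of $\mathcal O_{J_K}$ to $X$ is a direct sum of bundles, each filtered by tensor products of symmetric powers of $\Omega_X\subset V^\vee$. So $E\otimes E'$ has a nonzero section on $X$, for some tensor product $E'$ of symmetric powers of $V^\vee$. By (3.1), $E\otimes E'$ has nonnegative slope. The slope of $E'$ is at most zero, so the slope of $E$ is nonnegative. ∎

## §4 Rational curves with generic jets

Here we prove:

**4.1 Proposition.** *For every $K$ there is a $K$-generic rational curve on $X$.*

Fix a large integer $d$. For $x\in Y^0$, consider the polynomials
$$P(u)=x+p_1u+\dots+p_du^d,\qquad G(P)\equiv0 \bmod u^{d+1}.$$
Up to simultaneous scaling, these form an affine $X$-scheme $\operatorname{Spec}R$. Grade $R$ by giving $p_j$ weight $j$, and let $R_+$ be the ideal of positive weight.

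Since $Y^0$ is smooth, $R$ is locally a polynomial algebra with $r$ variables of each weight $1,\dots,d$, and
$$R_+^\ell/R_+^{\ell+1}=\operatorname{Sym}^\ell\Big(\bigoplus_{j=1}^dV^\vee\Big). \tag{4.1.1}$$
Here the $j$-th summand has weight $j$. Over $k(X)$ we take as variables the coefficients of $y(u)$.

For a finitely generated graded $R$-module $S$ which is not torsion over $X$, put
$$\rho_S(\tau)=\sum_w\operatorname{rk}(S_w)\tau^w,\qquad \delta_S(\tau)=\sum_w\deg(S_w)\tau^w,$$
$$h(S)=\limsup_{\tau\to1^-}\frac{-(1-\tau)\,\delta_S(\tau)}{\rho_S(\tau)}.$$
A finite graded resolution over the ambient polynomial ring shows that the coefficients grow at most polynomially. So both series converge for $|\tau|<1$.

By a **quotient domain** we mean a graded quotient $S$ of $R$ which is a sheaf of domains with $S_0=\mathcal O_X$. Let $n_j(S)\le r$ be the transcendence degree in $S$ of the variables of weight $j$, over the field generated by $k(X)$ and the variables of lower weight.

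**4.2 Lemma.** *Let $S$ be a quotient domain.*

1. $h(R)=\iota\sum_{j\le d}1/j$.
2. *If $\Phi:\mathcal O(-m)\to S_j$ is nonzero, with $j\ge1$, then some quotient domain $S'$ of $S/\Phi S$ has $h(S')\ge h(S)-m/j$.*
3. $h(S)\le\mu\sum_{j\le d}n_j(S)/j$.

*Proof.* By (4.1.1), $\delta_R/\rho_R=-\iota\sum_j\tau^j/(1-\tau^j)$. This gives (1).

For (3), filter $S$ by the powers of $R_+$. By (3.1) and (4.1.1), the $\ell$-th graded piece of $S_w$ has degree at least $-\mu\ell$ times its rank.

Over $k(X)$, choose a monomial order in which, at equal weight, a monomial with more factors is smaller. The standard monomials for $S$ form a basis compatible with the filtration. Hence
$$-\delta_S(\tau)\le\mu\sum_{\mathbf m\text{ standard}}\ell(\mathbf m)\,\tau^{\operatorname{wt}\mathbf m},$$
where $\ell(\mathbf m)$ is the number of factors.

The standard monomials are a finite disjoint union of sets of the form $\mathbf m_0\cdot\{\text{monomials in }\Xi\}$. Each $\Xi$ is a set of variables, necessarily algebraically independent in $S$. Summing over one such set,
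$$(1-\tau)\frac{\sum\ell(\mathbf m)\tau^{\operatorname{wt}\mathbf m}}{\sum\tau^{\operatorname{wt}\mathbf m}}\longrightarrow\sum_{\xi\in\Xi}\frac1{\operatorname{wt}\xi}.$$
At most $n_1+\dots+n_j$ elements of $\Xi$ have weight at most $j$. So this limit is at most $\sum n_j/j$, which gives (3).

For (2), put $\bar S=S/\Phi S$. Multiplication by $\Phi$ is injective, so
$$\rho_{\bar S}=(1-\tau^j)\rho_S,\qquad \delta_{\bar S}=(1-\tau^j)\delta_S+m\tau^j\rho_S.$$
Thus $h(\bar S)=h(S)-m/j$.

Take a prime filtration of $\bar S$. Its pieces are twists and shifts of integral graded quotients of $\bar S$, and twists and shifts do not change $h$. A piece which does not dominate $X$ has rank zero and nonnegative degree in every weight. It follows that $h(\bar S)$ is at most the largest value of $h$ on the remaining pieces. ∎

*Proof of (4.1).* For $d<j\le d_id$, the coefficient of $u^j$ in $G_i(P)$ is a map $\mathcal O(-d_i)\to R_j$. Impose these equations one at a time using (4.2.2), skipping those which already hold. We reach a quotient domain $S$ over which $G(P)=0$, with
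$$h(S)\ge\iota\sum_{j\le d}\frac1j-\sum_id_i\log d_i.$$
By (4.2.3), the sum $\sum_{j\le d}(r-n_j(S))/j$ is bounded independently of $d$. The harmonic series diverges. So for $d$ large there is an $m$ with $n_m=\dots=n_{m+K}=r$.

Write
$$y(u)=y_{<m}(u)+u^m(c_0+c_1u+\cdots).$$
The coordinates of $c_0,\dots,c_K$ are algebraically independent over the field $L_0$ generated by $k(X)$ and the coefficients of $y_{<m}$. The operator
$$E_i=\sum_{a\le i}\binom{-m}{i-a}u^aD^{(a)}$$
multiplies $u^{m+l}$ by $\binom li$. Thus $u^{-m-i}E_i(y-y_{<m})$ is a polynomial with constant term $c_i$.

The coordinates of these polynomials, for $i\le K$, are algebraically independent over $L_0(u)$. Indeed, in a relation we could clear denominators and common powers of $u$, and then set $u=0$. Therefore the $r(K+1)$ coordinates of $D^{(0)}y,\dots,D^{(K)}y$ are algebraically independent over $k$. So the curve defined by $P$ is $K$-generic. ∎

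## §5 A finite model for discs

We study deformations of arcs $u^e\beta$ through the vertex of $Y$. The construction is Drinfeld's [Dr], modified to record derivatives.

**5.0 Notation.** Let $\Theta$ be a polynomial in the coordinates of $\mathbb A^{r+c}$ and their Hasse derivatives of order at most $K_1$. We assume that $\Theta$ is divisible by $\Delta$, that it is nonzero on the jets of $Y^0$, and that it satisfies $\Theta(\lambda P)=\lambda^\theta\Theta(P)$ there, for every invertible function $\lambda(u)$. The basic example is $\Theta=\Delta$, with $K_1=0$.

Fix $e\ge1$, and put
$$M=K_1+2,\qquad m=\theta e,\qquad m_0=e\sum(d_i-1),\qquad L=(M+1)m-e-1.$$
For a ring $A$ and a monic $w\in A[u]$, let $A\langle w\rangle$ be the $w$-adic completion of $A[u]$.

**5.1 Definition.** Let $\mathbf A$ be the affine space of triples $(w,\bar y,\bar z)$. Here $w$ is monic of degree $m$, $\bar y$ consists of $r$ polynomials of degree $<(M+1)m$, and $\bar z$ consists of $c$ polynomials of degree $<Mm$.

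Consider the locally closed subscheme where $\Theta(\bar y,\bar z)$ is $w$ times a unit of $A\langle w\rangle$. It is locally defined by $m$ equations. On it, the endomorphism $G_z(\bar y,\bar z)$ of $A\langle w\rangle^c$ is injective on every fibre, and its cokernel is killed by $w$. So the cokernel is a vector bundle. Restrict to the part where its rank is $m_0$. Then
$$\mathcal C=\operatorname{coker}(w^MG_z)$$
is a vector bundle of rank $cMm+m_0$, killed by $w^{M+1}$.

The **model** $\mathcal Y$ is the zero scheme of the section $G(\bar y,\bar z)$ of $\mathcal C$. A point of $\mathcal Y$ is **base point free** if $w,\bar y,\bar z$ have no common root.

An arc $u^e\beta$, with $\beta$ an arc in $Y^0$ and $\Theta(\beta)(0)\ne0$, gives by truncation a point of $\mathcal Y$ with $w=u^m$. These points form a locally closed subvariety $\Sigma$. It is isomorphic to an open subset of the space of $L$-jets of $Y^0$. Note that
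$$\dim\Sigma+\iota e=r(M+1)m-m_0.$$

**5.2 Lemma.**

1. *Let $A$ be a complete Noetherian local ring, and let $P=(y,z)\in Y(A[[u]])$ reduce to an arc $u^e\beta$ as above. Let $w$ be the Weierstrass polynomial of $\Theta(P)$. Then $(w,\ y\bmod w^{M+1},\ z\bmod w^M)$ is an $A$-point of $\mathcal Y$.*
2. *Conversely, take any $A$-point of $\mathcal Y$, and any $y\in A\langle w\rangle^r$ with $y\equiv\bar y\bmod w^{M+1}$. Then there is a $z\equiv\bar z\bmod w^M$ with $G(y,z)=0$, and $\Theta(y,z)$ is $w$ times a unit.*
3. *$\mathcal Y$ is locally cut out in $\mathbf A$ by $\dim\mathbf A-\dim\Sigma-\iota e$ equations. At base point free points it has dimension exactly $\dim\Sigma+\iota e$.*

*Proof.* Change $y$ by a multiple of $w^{M+1}$, and $z$ by a multiple of $w^M$. Then $\Theta$ changes by a multiple of $w^2$, and $G$ changes by an element of the image of $w^MG_z$. This gives (1), and the last assertion of (2).

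For (2), write $G(y,\bar z)=w^MG_z\eta$ and $z=\bar z+w^M\zeta$. Since $w$ kills the cokernel of $G_z$,
$$G(y,z)=w^MG_z\big(\eta+\zeta+w^{M-1}H(\zeta)\big)$$
for a polynomial map $H$. We solve for $\zeta$ by iteration.

The count of equations in (3) follows from the definition. It remains to bound the tangent space at a base point free point, over an algebraically closed field $\kappa$.

By (2) the point comes from some $P\in Y^0(B)$, where $B=\kappa\langle w\rangle$. Apply the construction of (1) at each root of $w$. It gives a linear map from $\ker dG(P)\subset B^{r+c}$ to the tangent space, and this map is surjective by (2). If $(\xi_y,\xi_z)\in\ker dG(P)$ and $w^{M+1}$ divides $\xi_y$, then $w^M$ divides $\xi_z$, and the resulting tangent vector is zero.

Since $dG(P)$ is surjective, the projection $\ker dG(P)\to B^r$ is injective with cokernel isomorphic to $\operatorname{coker}G_z$. This has length $m_0$. So the tangent space has dimension at most $r(M+1)m-m_0$. ∎

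From now on $K_0$ is the larger of the values of $L$ for $\Theta=\Delta$ and $e=1,2$.

**5.3 Lemma.** *Let $f$ be a $K_0$-generic curve over $k_1$, given by $P\in Q_d$. Let $g=\prod(u-t_l)^{e_l}$, where the $t_l$ are algebraically independent over $k_1$ and $e_l\in\{1,2\}$. Put $d'=d+\deg g$. Then*
$$\dim_{gP}Q_{d'}\le\chi(d')+x(f).$$

*Proof.* Let $Z$ be a component through $gP$. Suppose first that its generic member has no base point. Let $T$ be the completed local ring of $Z$ at $gP$, modulo a minimal prime.

Expand the universal polynomial at $t_l$, and multiply by a fixed polynomial with generic coefficients. By (5.2.1) we get a map from $\operatorname{Spec}T$ to the model for $\Delta$ and $e_l$. The closed point goes to the generic point of $\Sigma$, and the generic point goes to the base point free locus. So the map factors through a component in which $\Sigma$ has codimension $\iota e_l$, by (5.2.3).

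By Krull's theorem, the locus in $\operatorname{Spec}T$ which maps into $\Sigma$ for every $l$ has dimension at least $\dim Z-\iota\deg g$. On this locus the universal polynomial is divisible by $g$. So the locus has dimension at most $\dim_PQ_d=\chi(d)+x(f)$, and the bound follows.

In general, suppose the generic member of $Z$ has a base divisor of degree $a$. Multiplication of binary forms is finite after projectivising. So $Z$ consists of the products of forms of degree $a$ with the members of a closed irreducible cone $Z'\subset Q_{d'-a}$, whose generic member has no base point. This $Z'$ contains $g'P$ for a factor $g'$ of $g$. By the first case,
$$\dim Z\le a+\chi(d'-a)+x(f)\le\chi(d')+x(f),$$
since $\iota\ge1$. ∎

## §6 Existence of bubbles

**6.0 Definition.** Let $O=\kappa[[s]]$. A **disc** is a point $P\in Y(O[[u]])$. It is a **bubble of degree $e\ge1$ on the arc** $\beta\in Y^0(\kappa[[u]])$ if $P\equiv u^e\beta\bmod s$ and the coordinates of $P$ have no common factor.

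A bubble maps the punctured spectrum of $O[[u]]$ to $X$. By differentiating in $u$, it also maps it to each $J_K$. The bubble **avoids** a subset of $J_K$ if the image misses that subset.

**6.1 Proposition.** *Some $K_0$-generic arc carries a bubble of degree at most two.*

*Proof.* By (4.1) there is a $K_0$-generic curve $P\in Q_d$. For $t$ transcendental, $u^dP(t+u+s/u)$ is a bubble on $P(t+u)$. So we may choose a bubble of least degree $e$ on a $K_0$-generic arc $\beta$. We take $\beta$ to be defined over an algebraically closed field $\kappa$.

Suppose $e\ge3$. Let $\mathcal Y$ be the model for $\Delta$ and $e$, and let $T$ be the completed local ring of $\mathcal Y_\kappa$ at the point given by $u^e\beta$. By (5.2.2), the universal point comes from a deformation $P\in Y(T[[u]])$ of $u^e\beta$. Choose a coordinate which is nonzero at $\beta(0)$. Let $g\in T[u]$ be the Weierstrass polynomial of that coordinate of $P$. It has degree $e$.

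For a prime $\mathfrak p$ of $T$, let $a(\mathfrak p)\le e$ be the degree of $\gcd(w,\bar y,\bar z)$ at $\mathfrak p$. This is the degree of the common factor of the coordinates of $P$, because any common factor divides $\Delta(P)$.

*We claim that $a(\mathfrak p)$ is $0$ or $e$.* Otherwise, pull $P$ back to a complete discrete valuation ring dominating $T/\mathfrak p$, and divide by the common factor. The result is a bubble of smaller degree on $\beta$.

Thus $\operatorname{Spec}T=H\cup Z$, where $H$ is the closure of $\{a=0\}$ and $Z=\{a=e\}$. Over $Z$ we have $P=g\beta'$, where $\beta'$ is a deformation of $\beta$. Let $Z'\subset Z$ be the closed subset where $g$ has only one root. Points of $Z'$ map to translates, in $u$, of points of $\Sigma$. So
$$\dim Z'\le\dim\Sigma+1<\dim\Sigma+\iota e-1. \tag{6.1.1}$$

*We claim that $H\cap Z\subset Z'$.* Otherwise there are primes $\mathfrak q\subset\mathfrak p$ with $a(\mathfrak q)=0$ and $\mathfrak p\in Z\setminus Z'$. Adjoin a root $\tau$ of $g$ to $T/\mathfrak q$, obtaining a complete local domain $T'$. Choose $\mathfrak p'$ over $\mathfrak p$, and a complete discrete valuation ring $O$ dominating $T'_{\mathfrak p'}$.

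The series $P(\tau+u)$ has coefficients in $T'$, and so defines a disc over $O$. Its coordinates have no common factor, as $a(\mathfrak q)=0$. Its reduction is $g(\tau+u)\beta'(\tau+u)$. The first factor vanishes at $u=0$ to an order $e'$ with $1\le e'<e$. The second specialises to $\beta$, and so is $K_0$-generic. This contradicts the choice of $e$.

The set $H\setminus Z'$ is nonempty, because of the given bubble. The set $Z\setminus Z'$ is nonempty, because of the disc $\prod_{i=1}^e(u-c_is)\cdot\beta$ with distinct $c_i\in\kappa$. So $\operatorname{Spec}T\setminus Z'$ is disconnected.

Grothendieck's connectedness theorem [SGA2, XIII 2.1] says the following. In the spectrum of a complete Noetherian local domain of dimension $D$, the zero locus of $h$ elements of the maximal ideal cannot be disconnected by removing a closed subset of dimension less than $D-h-1$. By (5.2.3) and (6.1.1) we have a contradiction. ∎

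**From now on $e\in\{1,2\}$ is the degree of a fixed bubble as in (6.1).**

**6.2 Lemma.** *Let $I\subset J_{K_1}$ be closed of codimension at least two. For every $K\ge K_1$ there is a bubble of degree $e$, on a $K$-generic arc, which avoids $I$.*

*Proof.* Multiply the bubble of (6.1) by a generic polynomial. Its reduction then gives the generic point of $\Sigma$ in the model for $\Delta$. Apply (5.2.2) with $y=\bar y+w^{M+1}y_1$, where $y_1$ has large degree and new transcendental coefficients. The point of the model is unchanged, so we again have a bubble $P$. Its arc is now $K$-generic.

We perturb $P$ so that it avoids $I$. Choose a nonzero section $\Phi$ of a line bundle on $J_{K_1}$ which vanishes on $I$. Extend $O$ so that the Weierstrass polynomial of $\Phi(P)$ splits.

Since $P$ maps the punctured spectrum into the smooth variety $Y^0$, there are an integer $a$ and a matrix $B$ over $O[[u]]$ with $s^a\in(P)$ and $dG(P)B=s^a\cdot\mathrm{Id}$. Let $v_1,\dots,v_h$ be the products of generators of $\ker dG(P)$ with $1,u,\dots,u^{K_1}$. Over $S=O[[\xi_1,\dots,\xi_h,u]]$ put
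$$P_\xi=P+s^{a+1}\Big(\sum\xi_iv_i+B\eta\Big).$$
The equation $G(P_\xi)=0$ reads $\eta+sH(\xi,\eta)=0$, where $H$ has order at least two. So it has a solution $\eta\in(\xi)^2S^c$. By Nakayama's lemma, $P_\xi$ and $P$ generate the same ideal.

Let $Z\subset\operatorname{Spec}S$ be the closure of the inverse image of $I$. It lies in $\{\Phi(P_\xi)=0\}$, so it is finite over $O[[\xi]]$. Suppose a component of $Z$ dominates $\operatorname{Spec}O[[\xi]]$. Then it is a divisor, and it contains a prime $(\xi,u-\tau)$ with $\tau\in sO$.

The completion of $S$ at this prime is $F[[\xi,u-\tau]]$, where $F=\operatorname{Frac}O$. By the choice of the $v_i$, the jet map to $J_{K_1}\otimes F$ is surjective on tangent spaces there, and hence flat. This contradicts the codimension of $I$.

So some nonzero $\rho\in O[[\xi]]$ vanishes on $Z$. Give the $\xi_i$ values in $sO$ with $\rho(\xi)\ne0$. The resulting bubble avoids $I$. ∎

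## §7 Attaching bubbles

**7.1 Definition.** Let $\kappa_\infty$ be the perfect closure of $\bigcup_Kk(J_K)$. A **jet subspace of level $j$** is a $\kappa_\infty$-subspace $W\subset\kappa_\infty^b$ contained in the generic fibre of $\bigwedge^j(V(-1))$.

A jet subspace is defined over $k(J_K)^{1/q}$ for some $K$ and $q$. It therefore pulls back to a subspace $W(f)$ along any $K$-generic curve $f$.

Let $f$ have degree $d$. A line subbundle $A\subset f^*\bigwedge^jV$ is given by a vector $a(u)$ of $b$ coprime polynomials, of maximal degree
$$\operatorname{ht}A=jd-\deg A.$$
We say that $A$ **lies in** $W$ if $a\in W(f)$.

Suppose $f'$ specialises to $f$, and let $A'\subset f'^*\bigwedge^jV$ be a line subbundle. Scale its vector $a'$ so that it is integral and nonzero modulo $s$. The reduction is a polynomial multiple of the vector of a line subbundle $A$, which we call the **limit** of $A'$. We have $\operatorname{ht}A\le\operatorname{ht}A'$. If $f$ is $K$-generic and $A'$ lies in $W$, then so does $A$.

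**7.2 Proposition.** *Let $\mathcal W$ be a finite set of nonzero jet subspaces. There are constants $K$ and $C$, and a jet subspace $W^\flat\subsetneq W$ for each $W\in\mathcal W$, with the following property.*

*Let $f$ be a $K$-generic curve of degree $d$ over an algebraically closed field $k_1$, and let $0\le N\le d/C$ be an integer. Then there is a curve $f'$ of degree $d'$, specialising to $f$, such that:*

1. $x(f')\le x(f)$.
2. *$d'=d+eN'$, where $N'\ge0$ and $N-x(f)-C\le N'\le N$.*
3. *Suppose $A'\subset f'^*\bigwedge^jV$ lies in $W\in\mathcal W$. Suppose its limit $A$ is defined over $k_1$ and does not lie in $W^\flat$. Then*
$$\deg A'-j\mu d'\le\deg A-j\mu d+Cx(f).$$

*Moreover, there are curves $f'$ of arbitrarily large degree which specialise to $f$ and satisfy (1).*

*Proof.* We divide the proof into four steps.

**Step 1. Good discs.** Choose $K_1$ and $q$ so that each $W\in\mathcal W$ is defined over $k(J_{K_1})^{1/q}$. Raising coordinates to the $q$-th power gives a subspace $W^{(q)}$ as in (3.2). Let $\omega$, $\nu$ and $\Psi_I$ be as in that lemma. They depend on $W$.

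For each $W$, fix a nonzero Plücker coordinate $\Psi_0$. We call the corresponding $\omega$ coordinates of $\kappa_\infty^b$ the pivot coordinates. Then $W^{(q)}$ is the row space of a matrix which is the identity in the pivot columns, and whose other entries are of the form $\pm\Psi_I/\Psi_0$.

Let $\Theta$ be the product of $\Delta$, all the $\Psi_0$, and a high power of a coordinate. Then $\Theta$ is represented by a polynomial as in (5.0). Each of our matrices has the form $B/\Theta$, with $B$ a polynomial matrix. Let $I\subset J_{K_1}$ be the union of the base loci of the Plücker coordinates. It has codimension at least two.

Let $\mathcal Y$ be the model for $\Theta$ and $e$, and put $K=\max(L,K_0)$. Take a bubble from (6.2), multiplied by a generic polynomial. It gives a map $\operatorname{Spec}O\to\mathcal Y$ which sends the closed point to the generic point of $\Sigma$. Let $\mathcal Y^\circ$ be a reduced irreducible component containing the image.

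The generic point of $\mathcal Y^\circ$ is base point free, and its $K_1$-jets at the roots of $w$ lie outside $I$. Indeed, both conditions are open, and they hold for the bubble. By (5.2.3), $\dim\mathcal Y^\circ=\dim\Sigma+\iota e$.

Let $\mathcal Y'$ be the normalised blow up of $\mathcal Y^\circ$ along the closure of $\Sigma$. Choose a prime divisor $\Sigma'\subset\mathcal Y'$ dominating $\Sigma$.

Call a disc over $O=\kappa[[s]]$ **good** if its point of $\mathcal Y$ comes from an injective local homomorphism $\mathcal O_{\mathcal Y',\Sigma'}\to O$. Good discs exist by (5.2.2). A good disc is a bubble of degree $e$. It avoids $I$, since $\Theta$ vanishes on $I$. Its reduction determines a point $\sigma\in\Sigma'(\kappa)$ lying over the generic point.

**Step 2. The subspace $W^\flat$.** Fix $W$. For a good disc $P$ put
$$E=\{v\in O[[u]]^\omega: vB(P)\equiv0\bmod w\}.$$
The pivot projection identifies $E$ with the module of vectors in $O[[u]]^b$ which lie in $W^{(q)}(P)$. This module is saturated in $O[[u]]^b$. It is therefore reflexive, and so free.

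The maximal minors of a basis have no common factor. The same is true of the $\Psi_I(P)$, because $P$ avoids $I$. So the two agree up to a unit, and $E\subset O[[u]]^\omega$ has determinant $\Psi_0(P)$. Consequently the reduction
$$E_\sigma\subset\kappa[[u]]^\omega$$
of $E$ has colength $\nu e$.

The quotient $E/wO[[u]]^\omega$ is the kernel of a map of finite free $O$-modules. That map is obtained by flat base change from $\mathcal O_{\mathcal Y',\Sigma'}$. So $E_\sigma$ depends only on $\sigma$.

For $0\ne v\in\kappa^\omega$ define
$$\ell_\sigma(v)=\min\{h: u^h\tilde v\in E_\sigma\text{ for some }\tilde v\in\kappa[[u]]^\omega\text{ with }\tilde v(0)=v\}.$$
This is at most $\nu e$, and it is unchanged by extending $\kappa$. Comparing colengths, every basis $v_1,\dots,v_\omega$ satisfies
$$\sum_i\ell_\sigma(v_i)\ge\nu e. \tag{7.2.1}$$

The variety $\Sigma'$ dominates $J_L$. Let $\Omega$ be an algebraically closed extension of $k(J_L)$ of infinite transcendence degree. Let $\sigma_1,\dots,\sigma_\gamma$ be the generic points of $\operatorname{Spec}(k(\Sigma')\otimes_{k(J_L)}\Omega)$. For $0\ne v\in\Omega^\omega$, let $\bar\ell(v)$ be the average of the $\ell_{\sigma_i}(v)$.

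By (7.2.1), the vectors with $\bar\ell(v)<\nu e/\omega$ do not contain a basis. Their span is thus a proper subspace. It is invariant under $\operatorname{Aut}(\Omega/k(J_L))$, so it is defined over the perfect closure of $k(J_L)$. Transport it to $W^{(q)}$ by the pivot projection, and take $q$-th roots. This defines $W^\flat\subsetneq W$.

By (3.2), every vector $v$ outside this span satisfies
$$\bar\ell(v)\ge qej(1-\mu). \tag{7.2.2}$$

**Step 3. Smoothing.** Decrease $N$ to a multiple of $\gamma$. Let $P_f$ define $f$. Let $t_1,\dots,t_N$ be algebraically independent over $k_1$, in a large algebraically closed field $k'$.

The jet of $f$ at a transcendental point $t$ embeds $k(J_L)$ in $\overline{k_1(t)}$. Over this field $\Sigma'$ has $\gamma$ generic points as above. For each $l$ choose one of them, using each equally often. Embed its residue field in $k'$, over $k_1$, with $t\mapsto t_l$. This gives points $\sigma^{(l)}\in\Sigma'(k')$.

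To allow for the last assertion of (7.2), let $g_1$ be a product of further linear factors with new transcendental roots. For (1)–(3) we take $g_1=1$. Put
$$P^0=g_1\prod_l(u-t_l)^e\cdot P_f,\qquad D=d+\deg g_1+Ne.$$
We assume that
$$D\ge N(M+1)m. \tag{7.2.3}$$
This holds if $N\le d/C$ with $C$ large. It also holds for any $N$ if $\deg g_1$ is large.

Choose $\lambda_l\in k'[u]$, with $\lambda_l(0)\ne0$, so that the arc $\lambda_l(u)P^0(t_l+u)$ gives the image of $\sigma^{(l)}$ in $\Sigma$. This is possible because both determine the same $L$-jet of $X$.

We work near the point $(P^0,\sigma^{(1)},\dots,\sigma^{(N)})$ of
$$\mathbb A^{(r+c)(D+1)}_{k'}\times(\mathcal Y'_{k'})^N.$$
The first factor parametrises vectors $P$ of polynomials of degree at most $D$.

First require that $(\bar y_l,\bar z_l)$ be the remainders of $\lambda_l(u)P(t_l+u)$ modulo $w_l^{M+1}$ and $w_l^M$. This is $r(M+1)m+cMm$ equations for each $l$. The resulting locus has dimension at least
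$$(r+c)(D+1)-N(cMm+m_0).$$

On this locus consider the map of vector bundles
$$\bigoplus_i\mathcal O[u]_{\le d_iD}\longrightarrow\bigoplus_l\mathcal C_l,\qquad (F_i)\mapsto\big(\lambda_l^{d_i}F_i(t_l+u)\big).$$
It is surjective near our point, by (7.2.3). The section $G(P)$ lies in its kernel, because its image in $\mathcal C_l$ is that of $G(\bar y_l,\bar z_l)$. So $G(P)=0$ imposes only $\sum(d_iD+1)-N(cMm+m_0)$ further equations. We obtain a germ $Z$ of dimension at least $\chi(D)$.

Let $s_l$ be a local equation of $\Sigma'$ in the $l$-th factor. Where $s_l=0$, the polynomial $P$ is divisible by $(u-t_l)^e$. The fibres of $\Sigma'\to\Sigma$ near $\sigma^{(l)}$ have dimension $\iota e-1$. By (5.3), applied to $g_1P_f$,
$$\dim\big(Z\cap\{s_1=\dots=s_N=0\}\big)\le\chi(D-Ne)+x(f)+N(\iota e-1)=\chi(D)+x(f)-N.$$
By Krull's theorem, at least $N-x(f)$ of the $s_l$ are nonzero on a component of $Z$ of maximal dimension. Choose a $k'[[s]]$-point of this component, through our point, along which they stay nonzero. Call these indices $l$ good. For good $l$, the disc $\lambda_lP(t_l+u)$ is good, with reduction $\sigma^{(l)}$.

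Let $f'$ be the curve obtained from $P$ by removing its base points over $k'((s))$. Its equation reduces to $g'P_f$, where $g'$ divides $g_1\prod(u-t_l)^e$. So (1) follows from (5.3) and the semicontinuity of local dimension.

Since good discs have no base points, $g'$ is divisible by $(u-t_l)^e$ for every good $l$. Taking $N$ and $\deg g_1$ large proves the last assertion of (7.2). If $g_1=1$, then $g'$ is exactly the product of these factors, which gives (2).

**Step 4. Degrees.** Let $a'$ and $a$ be the vectors of $A'$ and $A$. Write $a'\equiv\phi a\bmod s$, and put $h_l=\operatorname{ord}_{t_l}\phi$. Then
$$\operatorname{ht}A'\ge\operatorname{ht}A+\sum h_l.$$

Let $v_l$ be the pivot part of $a(t_l)^q$. For good $l$, the pivot part of $a'(t_l+u)^q$ lies in the module $E$ of Step 2. Reducing modulo $s$ gives
$$qh_l\ge\ell_{\sigma^{(l)}}(v_l).$$

Now $A$ is defined over $k_1$ and does not lie in $W^\flat$. By (7.2.2) and the choice of the $\sigma^{(l)}$,
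$$\sum_{l=1}^N\ell_{\sigma^{(l)}}(v_l)\ge Nqej(1-\mu).$$
At most $x(f)$ indices fail to be good, and each contributes at most $\nu e$ to this sum. Hence
$$\operatorname{ht}A'\ge\operatorname{ht}A+j(1-\mu)(d'-d)-Cx(f).$$
This is (3). ∎

## §8 Balancing

For a curve $f$ of degree $d$, write $f^*V=\bigoplus\mathcal O(a_i)$ with $a_1\ge\dots\ge a_r$. Put
$$\alpha(f)=(a_1/d-\mu,\ \dots,\ a_r/d-\mu)\in\mathbb R^r.$$
The entries are non-increasing and have sum zero. They are bounded, since $a_i\le d$.

For such a vector $\alpha$, and $1\le j<r$, put
$$\varphi_j(\alpha)=\alpha_1+\dots+\alpha_j,\qquad c_j(\alpha)=\alpha_j-\alpha_{j+1}.$$
Both are nonnegative. The Euclidean inner product is given by
$$\langle\alpha,\alpha'\rangle=\sum_jc_j(\alpha)\varphi_j(\alpha').$$

Call $f$ **$\epsilon$-admissible** if $d\ge1/\epsilon$, $x(f)\le\epsilon d$, and $f$ is $K$-generic for some $K\ge1/\epsilon$. Such curves exist for every $\epsilon>0$, by (4.1) and the last assertion of (7.2). So
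$$\mathcal P=\bigcap_{\epsilon>0}\overline{\{\alpha(f): f\text{ is }\epsilon\text{-admissible}\}}$$
is compact and nonempty.

**8.1 Proposition.** $0\in\mathcal P$.

*Proof.* Let $\alpha^*\in\mathcal P$ have least norm, and suppose $\alpha^*\ne0$. Then the set $\mathcal B=\{j:c_j(\alpha^*)>0\}$ is nonempty.

Call $f$ **$\epsilon$-close** if it is $\epsilon$-admissible and $|\alpha(f)-\alpha^*|\le\epsilon$. Such curves exist for every $\epsilon>0$. If $\epsilon$ is small and $j\in\mathcal B$, then $f^*\bigwedge^jV$ has a unique line subbundle $A_j(f)$ of maximal degree. It is defined over the same field as $f$, and
$$\deg A_j(f)-j\mu d=d\,\varphi_j(\alpha(f)).$$
Every other line subbundle has degree smaller by at least $d\,c_j(\alpha(f))$.

A **type** is a tuple $(W_j)_{j\in\mathcal B}$, where $W_j$ is a nonzero jet subspace of level $j$. Its size is $\sum\dim W_j$. We say that $f$ has this type if $A_j(f)$ lies in $W_j$ for all $j\in\mathcal B$. Let $D_0=\sum_{j\in\mathcal B}\binom rj$.

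**Claim.** *For every $i\ge0$ there are an $\epsilon_i>0$ and a finite set $\mathfrak T_i$ of types of size at most $D_0-i$, such that every $\epsilon_i$-close curve has a type in $\mathfrak T_i$.*

For $i=D_0$ this is absurd, so the claim proves the proposition.

For $i=0$ take the full spaces. Suppose the claim holds for $i$. Apply (7.2) to all the subspaces occurring in $\mathfrak T_i$. Form $\mathfrak T_{i+1}$ by replacing, in all possible ways, one entry $W_j$ of a type in $\mathfrak T_i$ by $W_j^\flat$, discarding any tuple with a zero entry.

Suppose no $\epsilon_{i+1}$ works. Then there is a sequence of $\epsilon$-close curves $f$, with $\epsilon\to0$, none of which has a type in $\mathfrak T_{i+1}$.

Fix a small $\eta>0$, and apply (7.2) to each $f$ with $N=\lfloor\eta d\rfloor$. We get curves $f'$ with $d'/d\to1+e\eta$. Passing to a subsequence, $\alpha(f')\to\alpha'$. By (7.2), $x(f')\le x(f)$, and $f'$ is at least as generic as $f$. So $\alpha'\in\mathcal P$, and therefore $|\alpha'|\ge|\alpha^*|$.

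Take the limit of a line subbundle of maximal degree in $f'^*\bigwedge^jV$. Heights do not increase in the limit, so
$$\varphi_j(\alpha')\le\varphi_j(\alpha^*)+re\eta\qquad\text{for all } j. \tag{8.1.1}$$
Put
$$\Gamma=|\alpha'|^2-\langle\alpha',\alpha^*\rangle=\sum_jc_j(\alpha')\big(\varphi_j(\alpha')-\varphi_j(\alpha^*)\big).$$
Since $|\alpha'|\ge|\alpha^*|$, (8.1.1) gives
$$0\le|\alpha'-\alpha^*|^2\le2\Gamma\le C_1\eta, \tag{8.1.2}$$
where $C_1$ depends only on $X$.

Take $\eta$ small, and go far enough along the sequence. By (8.1.2), $f'$ is $\epsilon_i$-close. So it has a type $(W_j)\in\mathfrak T_i$.

For $j\in\mathcal B$, the limit of $A_j(f')$ has degree at least $\deg A_j(f')-j(d'-d)$. By (8.1.2) this exceeds $\deg A_j(f)-d\,c_j(\alpha(f))$. So the limit is $A_j(f)$, and $f$ also has type $(W_j)$.

Since $f$ has no type in $\mathfrak T_{i+1}$, none of the $A_j(f)$ lies in $W_j^\flat$. Thus part (3) of (7.2) applies for every $j\in\mathcal B$. Dividing by $d$ and passing to the limit,
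$$(1+e\eta)\,\varphi_j(\alpha')\le\varphi_j(\alpha^*)\qquad\text{for } j\in\mathcal B.$$
Together with (8.1.1), this gives
$$\Gamma\le e\eta\Big(-\sum_{j\in\mathcal B}c_j(\alpha')\varphi_j(\alpha')+r\sum_{j\notin\mathcal B}c_j(\alpha')\Big).$$
By (8.1.2), the expression in brackets tends to $-|\alpha^*|^2<0$ as $\eta\to0$. So $\Gamma<0$ for small $\eta$, which contradicts (8.1.2). This proves the claim. ∎

## §9 Proof of (1.1) and corollaries

*Proof of (1.2).* By (8.1), curves with the required degree and splitting type exist over extensions of $k$. The curves of given degree and splitting type form a constructible subset of $Q_d$, defined over $k$. If this subset is nonempty, it has a $k$-point. ∎

*Proof of (1.1).* In characteristic zero this is [Ko, V.2.13], so assume $p>0$. If $n\le2$, or if $\iota\ge n$, then $X$ is a projective space, a quadric or a del Pezzo surface. These are rational, and hence separably rationally connected.

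Otherwise apply (1.2) with $\epsilon<\iota/(n+1)$. Then $f^*V$ is ample, and so is its quotient $f^*T_X$. ∎

*Proof of (1.3).* Since $K_X=\mathcal O(-\iota)$, condition (1) says that $X$ is Fano. So (1) implies (3), by (1.1). Clearly (3) implies (2), and (2) implies (1) by [Ko, IV.1.11]. ∎

*Proof of (1.4).* As in [KM, 5.6], we deform a curve out of the boundary. By adjunction, $D$ is a Fano complete intersection of dimension at least three. Its bundle $V_D$ is the Atiyah extension of $T_D$ by $\mathcal O_D$ associated with $\mathcal O_D(1)$.

There is a curve $g:\mathbb P^1\to D$ with $g^*V_D$ ample. This follows from (1.2), unless $D$ is a linear space or a quadric. In those cases $T_D$ is globally generated. By attaching a line to a very free curve and smoothing, we get very free curves of two consecutive degrees. On one of degree prime to $p$ the extension does not split, and so it is ample.

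Let $P$ define $g$, let $d$ be its degree, and let $F$ be the equation of $D$. Since $H^1(g^*V_D)=0$, the map
$$(G,F):k[u]_{\le d}^{\,n+c+1}\longrightarrow\bigoplus_ik[u]_{\le d_id}\oplus k[u]_{\le\delta d}$$
is smooth at $P$. So $P$ deforms to a solution of $G=0$ on which $F$ is a nonzero constant. The resulting curve $f$ meets $D$ only at $\infty$.

The bundle $T_X(-\log D)|_D$ is the Atiyah extension associated with $\mathcal O_D(\delta)$. It is globally generated on $g$, and it is isomorphic to $V_D$ if $p\nmid\delta$. On $\mathbb P^1$, global generation and ampleness are open conditions, so they pass to a general such $f$.

If $p\mid\delta$, the forms $d\log(F/x_i^\delta)$ glue to a section of $\Omega_X(\log D)$ with residue one. This gives a nonzero map $f^*T_X(-\log D)\to\mathcal O$, so the bundle is not ample. ∎

*Proof of (1.5).* The family has a section by Tsen's theorem. Weak approximation then holds at places where the fibre is smooth and separably rationally connected. This is due to Hassett–Tschinkel and Tian–Zong; see [STZ, Theorem 1.4 and Remark 1.5] for arbitrary characteristic. Now apply (1.1). ∎
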